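\documentclass[oneside, 11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title[Competitive exclusion with many types]{Competitive exclusion for planar first-passage percolation with many types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider first-passage competition on $\Z^2$ between any finite number of types whose passage-time laws are continuous, stochastically ordered and have exponential moments. We prove that almost surely all surviving types have the same law, and that the probability that two types with different laws both reach distance $n$ decays at least like a stretched exponential. In particular, the Richardson model with any number of distinct rates has exactly one survivor. For two types, this last statement is the planar H\"aggstr\"om--Pemantle conjecture, recently proved by Amir, Elboim and Kozma. With three or more types, the usual monotone coupling is lost. The proof confines a faster type to narrow necks and speeds it up there at negligible entropic cost.
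\end{abstract}
\maketitle

\section{Introduction}
We consider $k$ infections that compete for the sites of $\Z^2$. Type $i$ starts from a finite set, needs a random time with distribution function $F_i$ to cross an edge, and keeps every site that it reaches first. A type \textit{survives} if it occupies infinitely many sites.

\medskip
The standard example is the Richardson model, in which $F_i$ is exponential with rate $\lambda_i$. This is the interacting particle system on $\{0,\dots,k\}^{\Z^2}$ with generator
\begin{align*}
\mathscr{L}f(\eta)=\sum_{x\colon \eta_x=0}\ \sum_{i=1}^k\lambda_i\,\#\{y\sim x\colon \eta_y=i\}\,\big[f(\eta^{x,i})-f(\eta)\big],
\end{align*}
where $\eta^{x,i}$ is $\eta$ with the value at $x$ set to $i$. H\"aggstr\"om and Pemantle \cite{HP98} showed that two types with equal rates can both survive, see also \cite{GM05,Hof05}, and conjectured that two types with different rates cannot. They proved this for all but countably many ratios of the rates \cite{HP00}. Garet and Marchand \cite{GM08} posed the problem for general stochastically ordered laws and showed that, in the plane, one of the two types has density zero. A half-plane version was settled in \cite{ADH20}. Very recently, Amir, Elboim and Kozma \cite{AEK26} proved the conjecture for the two-type Richardson model in two dimensions.

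\medskip
This article answers three questions that go beyond that theorem.
\begin{enumerate}[\bfseries (Q1)]
\item \textbf{Many types:} Can types of different strengths survive together when there are more than two competitors?
\item \textbf{General passage times:} Does exclusion hold for general stochastically ordered laws, where there is no Markov property?
\item \textbf{Size of the losers:} How far can the competition go on before it is decided?
\end{enumerate}

The main question is $\mathbf{(Q1)}$. With two types, making one of them faster can only help it, and the argument of \cite{HP00} rests on this. With three types, an accelerated type may block a second one and thereby release a third, which then blocks the first. We know of no earlier exclusion theorem for three or more distinct rates, even for generic ones.

We show that all survivors have the same law, and we give a stretched exponential bound in $\mathbf{(Q3)}$, which to our knowledge is new for two types as well. The qualitative statement for two exponential laws belongs to \cite{AEK26}. We do not use that paper. We have not compared the two proofs, and claim no priority for ideas they may share.

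The method comes from Jahnel and K\"oppl \cite{JK26}, who build on Mountford \cite{Mou95} and Ram\'irez--Varadhan \cite{RV96}. To exclude time-periodic behaviour in one dimension, they restrict the dynamics to a time-dependent finite region and produce a time shift there by a speed-up of small relative entropy. We use the same mechanism to shift the clock of one competitor against the others. Related changes of measure are used for fluctuations and geodesics in one-type first-passage percolation, see \cite{NP95,Cha19,DEP24}.

\subsection*{Organisation of the manuscript}
Section~\ref{sec:setting} contains the model and the results, and Section~\ref{sec:strategy} an outline of the proof. Sections~\ref{sec:front} and~\ref{sec:necks} deal with the geometry of the competition. The speed-up is constructed in Section~\ref{sec:speedup}, and its effect is analysed in Section~\ref{sec:comparison}, where we finish the proof. Open problems are collected in Section~\ref{sec:outlook}.

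\section{Setting and main results}\label{sec:setting}

\subsection{The competition model}
Write $\Lambda_n:=[-n,n]^2$. Fix disjoint non-empty finite sets $A_1,\dots,A_k\subset\Z^2$ and distribution functions $F_1,\dots,F_k$ that satisfy the following conditions.
\begin{enumerate}[\bfseries (F1)]
\item Each $F_i$ is continuous, $F_i(0)=0$, and $\int {\rm e}^{\alpha x}\,{\rm d}F_i(x)<\infty$ for some $\alpha>0$.
\item For all $i,j$, we have $F_i\le F_j$ or $F_j\le F_i$.
\end{enumerate}
If $F_i\le F_j$ and $F_i\neq F_j$, we call $F_i$ \textit{slower} and $F_j$ \textit{faster}. Let $q\geq2$ be the number of distinct laws among the $F_i$.

Under $\PP$, the directed edges $(x,y)$ of $\Z^2$ carry independent uniform variables $\xi_{xy}\in(0,1)$. The four variables $\xi_{xy}$ with tail $x$ are the \textit{variables of $x$}. At time $0$, the sites of $A_i$ have type $i$. A site $x$ that receives type $i$ at time $U(x)$ attempts to infect its neighbour $y$ at time $U(x)+F_i^{-1}(\xi_{xy})$, and succeeds if $y$ is still vacant. In that case $x$ is the \textit{parent} of $y$. Following parents back to time $0$ gives the \textit{ancestral line} of $y$. An edge only matters in the direction leaving the endpoint that is infected first, so this process has the same law as the usual one with undirected edges.

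Almost surely, no two attempts on a site are simultaneous, finitely many sites are infected in bounded time, every site is eventually infected, and geodesics exist for each law. We discard the exceptional null set. Constants $c,C>0$ may depend on the laws and on the initial sets, and may change from line to line.

\subsection{Main results}
Let $\mathscr{C}_n$ be the event that there are two types with different laws, each of which occupies a site outside $\Lambda_n$.

\begin{theorem}[Quantitative competitive exclusion]\label{thm:main}
Assume $\mathbf{(F1)}$ and $\mathbf{(F2)}$, and put $\kappa:=3^{2-q}/100$. Then, for all $n\ge1$,
\begin{align*}
\PP(\mathscr{C}_n)\le C\exp(-cn^{\kappa}).
\end{align*}
\end{theorem}

\begin{corollary}[Survivors have the same law]\label{cor:main}
Assume $\mathbf{(F1)}$ and $\mathbf{(F2)}$. Almost surely, all surviving types have the same law. The total number $Z$ of sites occupied by types with any other law satisfies
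\begin{align*}
\PP(Z>n)\le C\exp(-cn^{\kappa/2}).
\end{align*}
In particular, in the Richardson model on $\Z^2$ with pairwise distinct rates $\lambda_1,\dots,\lambda_k$, exactly one type survives, and the territory of the others has finite moments of all orders.
\end{corollary}

Several types with the same law can survive together, see \cite{HP98,Hof08}. The exponent $\kappa$ has not been optimised.

\subsection{Input from first-passage percolation}
For a law $F$, let $T_F(x,y)$ be the minimal sum of the weights $F^{-1}(\xi_{uv})$ along a directed path from $x$ to $y$. For the reason given above, it has the law of the usual undirected passage time. We use the following published results.

\begin{proposition}[Concentration and strict monotonicity]\label{prop:input}
For each $F$ satisfying $\mathbf{(F1)}$, there is a norm $\mu_F$ on $\R^2$ with the following properties.
\begin{enumerate}[(i)]
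\item For $x\in\Z^2$ with $\|x\|_1\ge2$ and $0\le u\le\|x\|_1^{1/2}$,
\begin{gather*}
\PP\big(|T_F(0,x)-\EE T_F(0,x)|\ge u\|x\|_1^{1/2}\big)\le C{\rm e}^{-cu},\\
\mu_F(x)\le \EE T_F(0,x)\le\mu_F(x)+C\|x\|_1^{1/2}\log\|x\|_1.
\end{gather*}
\item If $F'$ satisfies $\mathbf{(F1)}$ and is faster than $F$, then $\mu_{F'}\le\mu_F/\lambda'$ for some $\lambda'>1$.
\end{enumerate}
\end{proposition}

Part (i) is due to Kesten \cite{Kes93} and Alexander \cite[(3.7) and Theorem~3.2]{Ale97}. Part (ii) is due to van den Berg and Kesten \cite{BK93}; this form is \cite[Proposition~2.3]{GM08}. For exponential laws, (ii) follows from scaling.

\section{Proof strategy}\label{sec:strategy}
Suppose that a jump process with total rate $\mathbf{c}$ is run faster by a factor $1+\theta$ during a time $L$. It gains the time $\theta L$, while the relative entropy on path space is only of order $\mathbf{c}\theta^2L$. So a time shift $\tau$ is almost undetectable as long as
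\begin{align}\label{eq:heuristic}
\mathbf{c}\,\tau^2/L\ll1.
\end{align}
In \cite{JK26}, the rate $\mathbf{c}$ is controlled by restricting to a light cone. In our model a light cone is far too large, and the restriction has to come from the competition itself.

Suppose that several laws are still present at time $t$. Call the slowest of them weak, and follow a line of infection $\pi$ with a faster law. We first show that, at most times, $\pi$ passes through a neck of width $w=t^{0.29}$ between weak sites. Indeed, a wide channel would push the front forward faster than the weak law allows.

We then speed up the type of $\pi$ near these necks only, so that $\mathbf{c}$ is of order $w$. For $L=t^{0.99}$ we have $w^3\ll L$, and \eqref{eq:heuristic} allows a shift $\tau\gg w$. A line that is ahead of its neighbours by much more than $w$ cannot pass through another neck of width $w$. Hence two almost equally distributed configurations cannot both keep the competition open, and each time window of length $L$ costs a constant factor in probability.

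To see that the shift really puts $\pi$ ahead of its neighbours, we need a substitute for monotonicity. Near $\pi$, planarity arranges the competitors in a row. We show that the speed-up helps those at an even distance from $\pi$ in this row and harms those at an odd distance.

\section{Propagation bounds and flatness of the front}\label{sec:front}
From now on, $t$ is large and $o(1)$ refers to $t\to\infty$. We use the scales
\begin{align*}
\eps=t^{0.28},\quad w=t^{0.29},\quad \Delta=t^{0.51},\quad r=t^{0.52},\quad \ell=t^{0.53},\quad L=t^{0.99},
\end{align*}
the number $a=2^{-17}$, and a large constant $M$ that is fixed in the proof of Lemma~\ref{lem:flat}.

\subsection{Regular configurations}
We call $\xi$ \textit{regular at scale $t$} if the following holds inside $\Lambda_{2Mt}$, for each of the $q$ laws $F$.
\begin{enumerate}[\bfseries (R1)]
\item Every weight $F^{-1}(\xi_{xy})$ is at most $t^{0.01}$.
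\item For all sites $x,y$, the error $|T_F(x,y)-\mu_F(y-x)|$ is at most $\Delta$. It is at most $\eps$ if $\|x-y\|_1\le t^{0.54}$.
\item Every self-avoiding directed path with $N\ge t^{1/4}$ edges has at most $N/4$ edges with $\xi_{xy}\le2a$.
\end{enumerate}

\begin{lemma}\label{lem:regular}
The configuration is regular with probability at least $1-C\exp(-ct^{0.01})$.
\end{lemma}

\begin{proof}
For $\mathbf{(R1)}$, use the exponential moment and a union bound. Then $\mathbf{(R2)}$ follows from $\mathbf{(R1)}$ when $\|x-y\|_1\le t^{0.1}$. For the other pairs, use Proposition~\ref{prop:input}(i) with $u=ct^{0.01}$ and a union bound. Finally, $\mathbf{(R3)}$ fails with probability at most $Ct^2\sum_{N\ge t^{1/4}}4^N2^N(2a)^{N/4}$, and $8(2a)^{1/4}=1/2$.
\end{proof}

\subsection{Branches and the event of an open competition}
Choose an integer $n_0$ such that $\Lambda:=\Lambda_{n_0}\cap\Z^2$ contains all initial sets, and put $D:=\Lambda_{n_0+1/2}$. Let $\partial\Lambda$ be the set of directed edges leaving $\Lambda$, and let $K:=\#\partial\Lambda$.

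The \textit{branch} $b\in\partial\Lambda$ consists of the sites outside $\Lambda$ whose ancestral line leaves $\Lambda$ for the last time through $b$. All its sites have the same type. We draw a non-empty branch as a tree in $\R^2$, by joining each of its sites to its parent. These trees are disjoint outside $D$, and each crosses $\partial D$ exactly once.

Fix one of the laws, say $F_*$, and write $|\cdot|:=\mu_{F_*}$. Unless stated otherwise, distances and the open balls $B(x,R)$ refer to this norm. The \textit{radius} of a branch is the supremum of $|x|$ over its sites, or zero if it is empty. Fix also $b\in\partial\Lambda$, a set $S\subset\partial\Lambda$, and one of the $K+1$ closed intervals $I$ of equal length into which $[t,2t]$ is divided. Let $G=G(t,F_*,b,S,I)$ be the event that the following holds.
\begin{enumerate}[\bfseries (G1)]
\item The configuration is regular at scale $t$.
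\item All sites whose law is slower than $F_*$ lie in $\Lambda_{\sqrt t}$. Some branch with law $F_*$ leaves $\Lambda_{Mt}$. The branch $b$ has a law faster than $F_*$ and leaves $\Lambda_{Mt}$.
\item The branches in $S$ have radius at least $\max I$, and all others have radius at most $\min I$.
\end{enumerate}
Our goal is to bound $\PP(G)$. The rest of this section and Section~\ref{sec:necks} are deterministic and concern a fixed configuration in $G$.

A site outside $\Lambda$ is \textit{weak} if its law is $F_*$. Let $W\subset\R^2$ be the union of the weak branches, and let $R(x)$ be the distance from $x$ to $W$. Let $o$ be the head of the edge $b$, and let $\pi$ be a path in the branch $b$ from $o$ to the complement of $\Lambda_{Mt}$, along parent-to-child edges. As a curve, $\pi$ avoids $D\cup W$. We extend $U$ to $\R^2$ by its value at a nearest site.

Let $F_+$ be the slowest law faster than $F_*$. By Proposition~\ref{prop:input}(ii), we can fix $1<\lambda<\lambda'$ with $\mu_{F_+}\le|\cdot|/\lambda'$. Put $\beta:=1-1/\lambda$.

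\subsection{Propagation of the infection}
The constants in the next lemma do not depend on $M$, provided that $M$ is large.

\begin{lemma}[Propagation bounds]\label{lem:prop}
There is a constant $C_0$ such that the following holds.
\begin{enumerate}[(a)]
\item For $x\in\Lambda_{Mt}$, we have $U(x)\le|x|+C\Delta$. If also $x\in W$, then $U(x)\ge|x|-C\Delta$.
\item If $x,y\in\Lambda_{Mt}\setminus B(0,t/10)$ and $|x-y|\le10\ell$, then $|U(x)-U(y)|\le|x-y|+C\eps$.
\item Suppose that $x$ precedes $y$ on an ancestral line and $U(y)\le3t$. Then
\begin{align*}
|x-y|\le C\big(U(y)-U(x)+\eps\big).
\end{align*}
If the line has law $F_*$ and $U(y)-U(x)\le2\ell$, then $|x-y|\le U(y)-U(x)+C\eps$.
\item If the segment $[x,y]$ lies in $\Lambda_{Mt}\setminus B(0,t/10)$ and has distance at least $C_0\eps$ from $W$, then $U(y)\le U(x)+|x-y|/\lambda+C\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace points by nearest sites. If every site of a path has law $F$ or a faster one, then $U$ increases along the path by at most its $F$-passage time.

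(a) Using the slowest of all laws and $\mathbf{(R2)}$, we get $U\le C\Delta$ on $\Lambda_{\sqrt t+1}$. After its last visit to $\Lambda_{\sqrt t}$, a $T_{F_*}$-geodesic from $0$ to $x$ meets no law slower than $F_*$. This gives the upper bound. If $x\in W$, then $U(x)\ge T_{F_*}(z,x)$, where $z\in\Lambda$ is the start of its ancestral line. This gives the lower bound.

(b) By $\mathbf{(R2)}$, the $T_{F_*}$-geodesics between $x$ and $y$ cannot reach $\Lambda_{\sqrt t}$, and their passage times are at most $|x-y|+C\eps$.

(c) Let $g_0:=\min_iF_i^{-1}(2a)>0$. By $\mathbf{(R3)}$, a piece of an ancestral line in $\Lambda_{2Mt}$ with $N\ge t^{1/4}$ edges takes time at least $g_0N/2$. Hence no line leaves $\Lambda_{2Mt}$ by time $3t$, and the first bound follows. For the second, the first gives $|x-y|\le C\ell$. Now apply $\mathbf{(R2)}$ to $T_{F_*}(x,y)\le U(y)-U(x)$.

(d) Let $m=C'\eps$ with $C'$ large. If $|x-y|\le m$, use (b). Otherwise, cut the segment into pieces $[x',y']$ of length between $m/2$ and $m$. By $\mathbf{(R2)}$, a $T_{F_+}$-geodesic from $x'$ to $y'$ stays within distance $Cm$ of $x'$. For $C_0$ large, it contains no weak site, so all its sites have law $F_+$ or a faster one. Thus
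\begin{align*}
U(y')-U(x')\le|y'-x'|/\lambda'+2\eps\le|y'-x'|/\lambda,
\end{align*}
and we sum over the pieces.
\end{proof}

By (c), there is $C_1\ge3$ such that $U(x)\le3t$ implies $|x|\le C_1t$. We will also use
\begin{align}\label{eq:shortcut}
U(y)\le U(x)+|y-x|-\beta R(x)+C\eps
\end{align}
for $t/2\le|x|\le3t$ and $R(x)\le|y-x|\le5\ell$. To see this, apply (d) to the initial part of $[x,y]$ of length $R(x)-C_0\eps$, if this is positive, and (b) to the rest.

The next lemma adapts a two-type result of \cite{GM08}, which refines an argument of \cite{HP00}. A \textit{norming functional} for $x$ is a linear functional $\rho$ of norm one with $\rho(x)=|x|$.

\begin{lemma}[Flatness]\label{lem:flat}
If $t/3\le|x|\le C_1t$, then $\big|U(x)-|x|\big|\le C\Delta$ and $R(x)\le C\Delta$. In particular, for $t/2\le s\le3t$,
\begin{align*}
B(0,s-C\Delta)\subset\{U\le s\}\subset B(0,s+C\Delta).
\end{align*}
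\end{lemma}

\begin{proof}
Say that $x$ is \textit{ahead} if $|x|-U(x)\ge A\Delta$, where $A$ is a large constant. Choose $\delta\in(0,1/2)$ with $(1-\delta)/(1+\delta)>1/\lambda$. Suppose that $x$ is ahead, $|x|\ge t/3$ and $B(0,3|x|)\subset\Lambda_{Mt}$. We claim that every $y$ with $|y-2x|\le\delta|x|$ is ahead.

Applying a norming functional for $x$, we get
\begin{align*}
|p|\ge|x|+\frac{1-\delta}{1+\delta}\,|p-x|,\qquad p\in[x,y].
\end{align*}
Suppose that the segment comes within distance $C_0\eps$ of $W$, and let $p$ be the first such point. Lemma~\ref{lem:prop}(d) gives $|p|-U(p)\ge A\Delta-C\eps$, whereas (a) and (b) give $|p|-U(p)\le C\Delta$. This is impossible for large $A$. So (d) applies to the whole segment, and $|y|-U(y)\ge A\Delta-C\eps+c|y-x|\ge A\Delta$. This proves the claim.

Each application of the claim doubles the radius and enlarges the set of directions that are ahead by $\delta/2$ along the unit sphere. After a bounded number $N$ of steps, the entire sphere $\{|y|=2^N|x|\}$ is ahead. We choose $M$ such that $B(0,2^{N+3}C_1t)\subset\Lambda_{Mt}$. If $|x|\le2C_1t$, then $W$ crosses this sphere by $\mathbf{(G2)}$, which contradicts (a). Hence no point with $t/3\le|x|\le2C_1t$ is ahead. Together with (a), this proves the first bound.

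If $R(x)\ge2C'\Delta$, move radially outwards from $x$ by $C'\Delta$. By (d), this increases $|\cdot|-U$ by at least $\beta C'\Delta-C\eps$. For large $C'$ we reach a point that is ahead, which is a contradiction.
\end{proof}

\section{Restriction to narrow necks}\label{sec:necks}
For $y\in W\setminus D$, let $\gamma_y$ be the curve that runs straight from $0$ to the site in $\Lambda$ at which the branch of $y$ is attached, and then along that branch to $y$. It lies in $D\cup W$, so it avoids $\pi$.

\begin{lemma}[Existence of necks]\label{lem:neck}
For every $s\in[t,2t]$, there are $x_s\in\R^2$ with $|U(x_s)-s|\le C\eps$ and $y_1,y_2\in W$ at distance $R(x_s)$ from $x_s$, with the following property. The closed curve $\Gamma_s$ made of $\gamma_{y_1}$, $[y_1,x_s]$, $[x_s,y_2]$ and the reversal of $\gamma_{y_2}$ has non-zero winding number about $o$.
\end{lemma}

\begin{proof}
The set of sites infected by time $s$ is finite and connected, and contains $\Lambda\cup\{o\}$. It is therefore surrounded by a dual circuit, each edge of which separates an infected site from a vacant one, see \cite[Proposition~11.2]{Gri99}. Every point $x$ of this circuit satisfies $|U(x)-s|\le C\eps$ and $R(x)\le C\Delta$, by Lemmas~\ref{lem:prop}(b) and~\ref{lem:flat}.

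For $x$ on the circuit and a nearest point $y\in W$, let $\phi(x,y)$ be the total change of the argument about $o$ along $\gamma_y$ followed by $[y,x]$. This function is continuous on the compact set of all such pairs. If it never depended on the choice of $y$, it would give a continuous branch of $\arg(x-o)$ on the circuit. This is impossible, since the circuit surrounds $o$. So there are $x_s,y_1,y_2$ with $\phi(x_s,y_1)\ne\phi(x_s,y_2)$.
\end{proof}

Put $R_s:=R(x_s)$ and $B_s:=B(x_s,R_s)$. By Section~\ref{sec:front},
\begin{align}\label{eq:neck}
R_s\le C\Delta,\qquad \big||x_s|-s\big|\le C\Delta,\qquad |U-s|\le R_s+C\eps\ \text{ on }\overline{B_s},
\end{align}
and $\Gamma_s\subset B(0,s+C\Delta)$. A curve from $o$ to the outside of this ball has to meet $\Gamma_s$. If it avoids $D$ and $\Gamma_s\cap W$, then it meets $B_s$. We call this the \textit{crossing property}. In particular, $\pi$ meets every $B_s$.

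The next lemma is the main geometric step. It says that two wide necks of almost equal width force the front to gain on the weak speed.

\begin{lemma}[Advance of a wide channel]\label{lem:advance}
Let $R\ge w$ and $s,s'\in[t,2t]$. Assume that $5R\le s'-s\le r$ and $R_s,R_{s'}\in[R,(1+\beta/8)R]$. Then
\begin{align*}
|x_{s'}|-|x_s|\ge(1-Cr/\ell)(s'-s)+\beta R/2.
\end{align*}
\end{lemma}

\begin{proof}
Write $x=x_s$ and $x'=x_{s'}$, and let $y_1,y_2$ be the contact points of the later neck.

\smallskip
\textit{Step 1: The later loop winds around the earlier ball.}
By \eqref{eq:neck}, all values of $U$ on $\overline{B_s}$ are smaller than all values on $\overline{B_{s'}}$. Hence these balls are disjoint, and $\pi$ reaches $B_s$ before it meets $\Gamma_{s'}$. As $B_s$ is connected and disjoint from $\Gamma_{s'}$, this loop has non-zero winding number about every point of $B_s$. Since $\pi$ meets both balls, Lemma~\ref{lem:prop}(c) also gives $|x'-x|\le Cr$.

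\smallskip
\textit{Step 2: Straightening the loop.}
For $j=1,2$, let $z_j$ be the last site on $\gamma_{y_j}$ with $U(z_j)\le s'-\ell$. By $\mathbf{(R1)}$ and \eqref{eq:neck}, we have $|U(y_j)-U(z_j)-\ell|\le C\Delta$. By Lemma~\ref{lem:prop}(c), the arc of $\gamma_{y_j}$ from $z_j$ to $y_j$ lies in the convex set
\begin{align*}
E_j:=\big\{p\colon |p-z_j|+|y_j-p|\le U(y_j)-U(z_j)+C\eps\big\}.
\end{align*}
Let $B^-:=B(x,R_s-C_2\eps)$ with $C_2$ large. We claim that $B^-$ does not meet $E_j$. For $p\in E_j\cap B^-$, Lemma~\ref{lem:prop}(b) gives
\begin{align*}
U(p)\le U(z_j)+|p-z_j|+C\eps\le U(y_j)-|y_j-p|+C\eps.
\end{align*}
On the other hand, $R(p)\ge C_2\eps$ and $y_j\in W$, so \eqref{eq:shortcut} gives
\begin{align*}
U(y_j)\le U(p)+|y_j-p|-\beta C_2\eps+C\eps.
\end{align*}
These inequalities are incompatible for large $C_2$, which proves the claim.

The arc of $\Gamma_{s'}$ from $z_2$ through $0$ to $z_1$ lies in the convex set $B(0,s'-\ell+C\Delta)$. This set does not meet $B^-$ either, because $\ell\gg r$.

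If an arc lies in a convex set that does not contain $p$, then replacing it by its chord does not change the winding number about $p$. We do this for the three arcs above. By Step~1, the pentagon $z_1y_1x'y_2z_2$ has non-zero winding number about each $p\in B^-$. So $p$ lies in the convex hull of its vertices, and
\begin{align}\label{eq:cone}
x'-B^-\subset\overline{B(0,R_{s'})}+\big\{u_1(y_1-z_1)+u_2(y_2-z_2)\colon u_1,u_2\ge0\big\}.
\end{align}

\smallskip
\textit{Step 3: Cancelling the radii.}
Let $\rho$ and $\psi$ be norming functionals for $x$ and $x'-x$, respectively. We have $|y_j-z_j|\le\ell+C\Delta$ and
\begin{align*}
\rho(y_j-z_j)\ge|x|-|y_j-x|-|z_j|\ge\ell-Cr.
\end{align*}
Thus, for $\eta=Cr/\ell$ with $C$ large, the functional $\chi:=(1-\eta)\psi-\rho$ satisfies $\chi(y_j-z_j)\le0$. Apply $\chi$ to \eqref{eq:cone} and take the supremum over $B^-$. Since $\|\chi\|\le2$, we obtain
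\begin{align*}
\chi(x'-x)\le\|\chi\|\,(R_{s'}-R_s+C_2\eps)\le\beta R/4+C\eps.
\end{align*}
Moreover, \eqref{eq:shortcut} gives $|x'-x|\ge s'-s+\beta R-C\eps$. Therefore
\begin{align*}
|x'|-|x|\ge\rho(x'-x)
&=(1-\eta)|x'-x|-\chi(x'-x)\\
&\ge(1-\eta)(s'-s)+(3/4-\eta)\beta R-C\eps.
\end{align*}
As $\eta=o(1)$ and $\eps=o(R)$, the lemma follows.
\end{proof}

We call the elements of $w\Z$ \textit{grid times}, and say that $s$ is \textit{thin} if $R_s\le w$.

\begin{proposition}[Most necks are thin]\label{prop:thin}
In every subinterval of $[t,2t]$ of length $L/4$, at least half of the grid times are thin.
\end{proposition}

\begin{proof}
Consider first an interval of length at most $r$. Divide its non-thin grid times into at most $C\log t$ classes, according to the interval $(R,(1+\beta/8)R]$ that contains $R_s$, where $R=w(1+\beta/8)^j$ and $j\ge0$. In a non-empty class, choose greedily times $s_0<\dots<s_m$ with gaps at least $5R$. The class then has at most $C(m+1)R/w$ elements.

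Summing Lemma~\ref{lem:advance} and using \eqref{eq:neck}, we get
\begin{align*}
(1-Cr/\ell)(s_m-s_0)+m\beta R/2\le|x_{s_m}|-|x_{s_0}|\le s_m-s_0+C\Delta.
\end{align*}
Since $r^2/\ell=\Delta$ and $R\le C\Delta$, this gives $(m+1)R\le C\Delta$. So the interval contains at most $C\Delta(\log t)/w=o(r/w)$ non-thin grid times. Now cover the given interval by such intervals.
\end{proof}

\section{Relative entropy, speed-up, and the gain in time}\label{sec:speedup}

\subsection{Time windows}
Reveal the sites in the order of their infection, each together with its four variables. Let $\calF_\sigma$ describe what has been revealed by time $\sigma$. Conditionally on $\calF_\sigma$, the remaining variables are independent and uniform. We denote this conditional law by $\PP_\sigma$.

Choose $\sigma_1<\dots<\sigma_{J+1}$ in the middle half of $I$, with spacing $L$ and $J\ge ct^{0.01}$. Put
\begin{align*}
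N_j:=\big\{\PP_{\sigma_{j+1}}(G)>0\big\}\in\calF_{\sigma_{j+1}}.
\end{align*}
Up to a null set, $G\subset N_j$. Every $\xi\in N_j$ has a \textit{completion}, that is, a configuration in $G$ with the same variables at all sites infected by time $\sigma_{j+1}$. The completion has the same history as $\xi$ up to that time. We fix $j$ and abbreviate $\sigma=\sigma_j$, $\sigma'=\sigma_{j+1}$ and $N=N_j$.

\subsection{An adapted speed-up}
The necks were defined using the future, so we replace them by objects that are known in time. For an arbitrary configuration and a grid time $s\in[\sigma,\sigma+L/4]$, call a site $x$ a \textit{gate at time $s$} if $s-4w<U(x)\le s$ and the following holds. Every lattice path from $o$ to the complement of $\Lambda_{Mt}$ that avoids $\Lambda$ contains a site within distance $2w$ of $x$, or a weak site infected by time $s$.

If there are gates at time $s$, take the first in a fixed order of $\Z^2$. \textit{Mark} all sites of the branch $b$ that are infected during $(s,s+w]$ and lie within distance $C_3w$ of this gate, where $C_3$ is a large constant. Whether a site is marked is known before its variables are revealed. In every configuration, at most $CLw$ sites are marked.

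Put $\theta:=t^{-0.68}$. Given $\xi$, consider the variables of the marked sites that exceed $2a$. Independently and with probability $\theta$, replace each of them by a fresh uniform variable on $(0,a)$. We call the result $\tilde\xi$, and the corresponding Markov kernel $\Theta$.

\begin{lemma}[Entropic cost of the speed-up]\label{lem:cost}
For almost every history up to time $\sigma$, there is a probability measure $\QQ$ with $\QQ\Theta=\PP_\sigma$ and
\begin{align*}
H(\QQ\,|\,\PP_\sigma)\le C\theta^2Lw=Ct^{-0.08}.
\end{align*}
\end{lemma}

\begin{proof}
Define a probability density on $(0,1)$ by
\begin{align*}
f:=\Big(1-\frac{\theta(1-2a)}{a(1-\theta)}\Big)\mathbf{1}_{(0,a]}+\mathbf{1}_{(a,2a]}+\frac{1}{1-\theta}\,\mathbf{1}_{(2a,1)}.
\end{align*}
The replacement above turns a variable with density $f$ into a uniform one. Also,
\begin{align*}
\int f\log f\le\int(f-1)^2\le C\theta^2.
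\end{align*}
To define $\QQ$, continue revealing sites after time $\sigma$. Draw the variables of a marked site independently with density $f$, and those of an unmarked site uniformly. The chain rule for relative entropy and the bound on the number of marks give the entropy estimate.

Now carry out the replacements at each site as soon as it is revealed. Whether or not the site is marked, its four resulting variables are independent and uniform, conditionally on everything drawn before. Since $\QQ\ll\PP_\sigma$, every site is revealed exactly once. Hence $\tilde\xi$ has law $\PP_\sigma$.
\end{proof}

For $\xi\in N$, fix a completion and its path $\pi$. Let $\tau$ be the total amount by which the replacements reduce the passage times of the edges of $\pi$, measured with the law of the branch $b$.

\begin{lemma}[Gain of the speed-up]\label{lem:gain}
Uniformly in $\xi\in N$, the conditional probability that $\tau\ge t^{0.295}$ is $1-o(1)$.
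\end{lemma}

\begin{proof}
We work in the completion, which has the same gates and marks as $\xi$. Suppose that $s-2w$ is thin. By \eqref{eq:neck} and $\mathbf{(R1)}$, both endpoints of every edge of $W$ used by $\Gamma_{s-2w}$ are infected by time $s$. By the crossing property, the site nearest to $x_{s-2w}$ is a gate at time $s$. So Proposition~\ref{prop:thin} yields at least $cL/w$ grid times that have a gate.

Let $s$ be such a time and $x$ the chosen gate. The path $\pi$ has a site within distance $2w$ of $x$. By Lemma~\ref{lem:prop}(b), this site is infected within time $7w$ of $s$. By Lemma~\ref{lem:prop}(c), all sites of $\pi$ infected during $(s,s+w]$ are then marked, provided that $C_3$ is large. By $\mathbf{(R1)}$, there are at least $wt^{-0.01}-1\ge t^{1/4}$ of them, and they are consecutive. By $\mathbf{(R3)}$, at least half of the edges of $\pi$ leaving them have a variable larger than $2a$.

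In total, at least $ct^{0.98}$ edges of $\pi$ are eligible for replacement. The number actually replaced is binomial with mean at least $ct^{0.30}$. Each replacement gains at least $\min_i(F_i^{-1}(2a)-F_i^{-1}(a))$, which is positive because the $F_i$ are continuous. The claim follows from Chebyshev's inequality.
\end{proof}

\section{Comparison without monotonicity}\label{sec:comparison}
We now assume that both $\xi$ and $\tilde\xi$ belong to $N$, and show that this forces $\tau\le Cw$. We work with their completions, and put a tilde on objects that belong to the second one. The two histories agree up to time $\sigma$. At a site that is infected by time $\sigma'$ in both, the variables satisfy $\tilde\xi\le\xi$, with equality unless the site is marked. Marks always refer to $\xi$.

Let $\pi'$ be the part of $\pi$ infected by time $\sigma'$, and let $x_0$ be its last site with $U(x_0)\le\sigma$. Call a site $v$ \textit{disputed} if $d(v):=\min\{U(v),\tilde U(v)\}\le\sigma'$ and its infection time or its ancestral line differs between the two processes.

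\begin{lemma}[Localisation]\label{lem:local}
The disputed sites, the marked sites, and the sites of $\pi'$ after $x_0$ all lie within distance $CL$ of $x_0$.
\end{lemma}

\begin{proof}
For $\pi'$, use Lemma~\ref{lem:prop}(c). The marked sites lie within distance $Cw$ of sites of $\pi$ infected during $[\sigma-7w,\sigma']$, as in the proof of Lemma~\ref{lem:gain}.

Let $v$ be disputed, and let $p$ be its parent in a process that attains $d(v)$. If $p$ were neither disputed nor marked, it would make the same successful attempt on $v$ in the other process, and $v$ would not be disputed. Moreover, $d(v)-d(p)$ is at least the time that this attempt takes. Tracing back, we find a self-avoiding path to $v$ from an undisputed marked site, along which $d$ increases by at most $L$ in total.

Suppose that this path has $m\ge t^{1/4}$ edges. By $\mathbf{(R3)}$ for both completions, at least $m/2$ of them have a variable larger than $2a$ in both. Along each of these, $d$ increases by at least $g_0$. Hence $m\le CL$.
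\end{proof}

Let $B:=B(x_0,C_4L)$, with $C_4$ so large that all sites in Lemma~\ref{lem:local} have distance at least $L$ from the complement of $B$. Since $L=o(t)$, we have $\min I<|v|<\max I$ on $B$. By $\mathbf{(G3)}$, every site of $B$ belongs to a branch in $S$, in both processes.

The same branch may approach $\pi$ from the left and from the right, and we have to tell these two roles apart. The universal cover of $\R^2\setminus\operatorname{int}D$ is a closed half-plane. Outside $D$, the branches in $S$ lift to disjoint trees, each attached to the boundary line at one point. The attachment points depend only on $S$. Number them by consecutive integers, in their order along the line.

Fix a lift of $B$. For a site $v\in B$, let the \textit{index} $\iota(v)$ be the number of the lifted tree that contains the lift of $v$, and define $\tilde\iota(v)$ in the same way. We shift the numbering so that $\iota(x_0)=\tilde\iota(x_0)=0$. The index determines the type, in the same way in both processes.

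\begin{lemma}[Planar order]\label{lem:index}
In either process, neighbouring sites of $B$ have indices that differ by at most one, and all sites of the branch $b$ in $B$ have index $0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:flat}, the ancestral lines of the sites of $B$ stay in a ball $B(0,\sigma+CL)$ of radius less than $\max I$.

Suppose that two neighbours have indices $m$ and $m'\ge m+2$. Their paths in the lifted trees and the edge between them form a simple arc. It joins the attachment points $m$ and $m'$, and separates the attachment point $m+1$ from the lift of $\{|x|\ge\max I\}$. The tree $m+1$ reaches this set by $\mathbf{(G3)}$, but it is disjoint from the arc. This is a contradiction.

Next, suppose that a site $v\in B$ of the branch $b$ has a non-zero index. The paths in this branch from $o$ to $x_0$ and to $v$, together with $[x_0,v]$, form a closed curve in $B(0,\sigma+CL)$. Its lift is not closed, so it has non-zero winding number about $0$. By Lemma~\ref{lem:flat}, there is a point $y\in W$ within distance $C\Delta$ of $-(\sigma+C'L)x_0/|x_0|$. For large $C'$, it lies outside $B(0,\sigma+CL)$. Then $\gamma_y$ meets the closed curve, and it can only do so at a point $z\in[x_0,v]\subset B$. Lemma~\ref{lem:flat} gives $U(y)-U(z)\le CL$, whereas $|y-z|\ge t$. This contradicts Lemma~\ref{lem:prop}(c).
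\end{proof}

\begin{lemma}[Alternating monotonicity]\label{lem:alternate}
For every site $v\in B$, the following holds.
\begin{enumerate}[(i)]
\item If $U(v)\le\sigma'$ and $\iota(v)$ is even, then $\tilde U(v)\le U(v)$ and $\tilde\iota(v)=\iota(v)$.
\item If $\tilde U(v)\le\sigma'$ and $\tilde\iota(v)$ is odd, then $U(v)\le\tilde U(v)$ and $\iota(v)=\tilde\iota(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assign the time $U(v)$ to a violation of (i), and the time $\tilde U(v)$ to a violation of (ii). There are finitely many violations. Suppose that there is one, and take an earliest, at a site $v$. This site is disputed, so its neighbours lie in $B$.

Suppose that (i) fails at $v$, and let $p$ be its parent in the first process. Then (i) holds at $p$, so $\tilde U(p)\le U(p)$ and $\tilde\iota(p)=\iota(p)=\iota(v)$. Since $\tilde\xi\le\xi$ at $p$, this site attempts to infect $v$ in the second process no later than $U(v)$. As (i) fails, this attempt is unsuccessful and $\tilde\iota(v)\ne\tilde\iota(p)$. Thus $\tilde U(v)<U(v)$, and $\tilde\iota(v)$ is odd by Lemma~\ref{lem:index}. By minimality, (ii) holds at $v$. Hence $\iota(v)$ is odd, which is a contradiction.

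Suppose that (ii) fails at $v$, and let $p$ be its parent in the second process. Then (ii) holds at $p$, so $U(p)\le\tilde U(p)$ and $\iota(p)=\tilde\iota(p)=\tilde\iota(v)$ is odd. Marked sites have index $0$ by Lemma~\ref{lem:index}, so the variables of $p$ are unchanged. Therefore $p$ attempts to infect $v$ in the first process no later than $\tilde U(v)$. As before, $U(v)<\tilde U(v)$ and $\iota(v)$ is even. By minimality, (i) holds at $v$. Hence $\tilde\iota(v)$ is even, which is again a contradiction.
\end{proof}

\begin{proposition}[A large gain decides the competition]\label{prop:decide}
If $\xi$ and $\tilde\xi$ both belong to $N$, then $\tau\le Cw$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:alternate}(i), all sites of $\pi'$ belong to the branch $b$ in the second process too, and $\tilde U\le U$ on $\pi'$. The marked sites are infected before time $\sigma+L/3$. Summing the new passage times along $\pi'$, we get
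\begin{align}\label{eq:lead}
\tilde U(v)\le U(v)-\tau\qquad\text{for all }v\in\pi'\text{ with }U(v)\ge\sigma+L/2.
\end{align}
By Proposition~\ref{prop:thin}, the second process has a thin time $s\in[\sigma+5L/8,\sigma+7L/8]$. The path $\pi'$ avoids $D\cup\tilde W$. By Lemma~\ref{lem:flat}, it ends at distance at least $\sigma'-C\Delta$ from the origin. So the crossing property shows that it meets $\tilde B_s$.

We thus find a site $v\in\pi'$ with $|\tilde U(v)-s|\le Cw$, within distance $Cw$ of a site that is weak in the second process. In particular, \eqref{eq:lead} applies to $v$. We have $\tilde\iota(v)=0$, while the weak site has a non-zero index. By Lemma~\ref{lem:index}, a shortest lattice path between the two contains a site $y$ with $\tilde\iota(y)=\pm1$. It satisfies $|y-v|\le Cw$ and $\tilde U(y)\le s+Cw\le\sigma'$. Lemma~\ref{lem:alternate}(ii) gives $U(y)\le\tilde U(y)$. Applying Lemma~\ref{lem:prop}(b) in both processes, we obtain
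\begin{align*}
U(v)\le U(y)+Cw\le\tilde U(y)+Cw\le\tilde U(v)+Cw\le U(v)-\tau+Cw.
\end{align*}
This is the claim.
\end{proof}

It remains to combine the estimates.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a history up to time $\sigma$, and draw $\xi$ from the measure $\QQ$ of Lemma~\ref{lem:cost}. Since $t^{0.295}\gg w$, Lemma~\ref{lem:gain} and Proposition~\ref{prop:decide} show that $\xi$ and $\tilde\xi$ both lie in $N$ with probability $o(1)$. By Lemma~\ref{lem:cost} and Pinsker's inequality,
\begin{align*}
\PP_\sigma(N)=(\QQ\Theta)(N)\le\QQ(N^c)+o(1)\le1-\PP_\sigma(N)+o(1),
\end{align*}
uniformly in the history and in the window. So, for large $t$, we have $\PP(N_j\,|\,\calF_{\sigma_j})\le2/3$ almost surely for every $j$. As $N_j\in\calF_{\sigma_{j+1}}$, it follows that
\begin{align}\label{eq:G}
\PP(G)\le\PP(N_1\cap\dots\cap N_J)\le(2/3)^J\le\exp(-ct^{0.01}).
\end{align}

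Take $M$ large enough for every choice of $F_*$, and let $n$ be large. Put $t_0:=n/M$ and $t_{j+1}:=t_j^{1/3}$. The $q-1$ intervals $(\sqrt{t_j},Mt_j]$, $0\le j\le q-2$, are disjoint. For each law, consider the supremum of $\|x\|_\infty$ over the sites with that law. On $\mathscr{C}_n$, two of these $q$ numbers exceed $n$, so one of the intervals contains none of them. Let $t=t_j$ for such an interval.

Let $F_*$ be the slowest law that occurs outside $\Lambda_{Mt}$. A faster law also occurs there, so $\mathbf{(G2)}$ holds for some $b$. There are $K$ branches and $K+1$ choices of $I$, so $\mathbf{(G3)}$ holds for some $I$ and $S$.

Thus, on $\mathscr{C}_n$, either the configuration is irregular at one of the scales $t_j$, or one of boundedly many events $G$ occurs. Since $t_j^{0.01}\ge cn^\kappa$, the theorem follows from Lemma~\ref{lem:regular} and \eqref{eq:G}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
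Every site is eventually infected, so some type survives. If two types with different laws survive, then $\mathscr{C}_n$ occurs for all $n$, and this has probability zero. If $Z>(2m+1)^2$, then $\mathscr{C}_m$ occurs, which gives the tail bound.
\end{proof}

\section{Outlook}\label{sec:outlook}
We expect the probability in Theorem~\ref{thm:main} to decay exponentially in $n$, but we do not prove this. Our bound is limited by the width of the necks, and by the requirement that $\mathbf{(R2)}$ hold everywhere. An exponential bound would call for necks of bounded width and for a version of Lemma~\ref{lem:advance} that tolerates a small density of irregular places.

\medskip
We also do not treat dimensions $d\ge3$. Planarity is used twice, once to find the necks and once in Lemma~\ref{lem:index}. In higher dimensions, three surviving branches can touch each other pairwise in the same region, so that the parity argument of Lemma~\ref{lem:alternate} is not available.

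\medskip
Finally, it would be natural to replace $\mathbf{(F2)}$ by the weaker assumption that the limit shapes of different laws are strictly nested. The first obstacle is Lemma~\ref{lem:prop}(b), which uses the ordering of the passage times on individual edges.

\end{document}
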